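\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\newcommand{\F}{\mathbb F}
\begin{document}
\title{Transformations of Matrix Structures Yield Subquadratic Dynamic Characteristic Polynomials and Faster Dynamic Distances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The determinant of an $n\times n$ matrix can be maintained in subquadratic time per change of an entry. For the characteristic polynomial the best bound has been quadratic since the work of Frandsen and Sankowski of 2008, and even that bound requires the matrix to have few invariant factors. We maintain the characteristic polynomial of any matrix over any field by a randomized algorithm that uses $O(n^{1.58})$ arithmetic operations per change in the worst case. We build on Pan's method of transforming matrix structures by Vandermonde multipliers and compressing the result hierarchically, but make the compression exact. With an extra factor of essentially $d$, the same bound covers the determinant and the entries of the inverse of a polynomial matrix of degree $d$. As a consequence we decrease the update and query time for exact distances in a fully dynamic unweighted digraph from $O(n^{1.673})$ to $O(n^{1.58})$. For small integer weights we obtain the same time for the detection of negative cycles and for the minimum weight of a perfect matching. The recently announced bound $\omega\le 9/4$ on the exponent of matrix multiplication lowers our exponent for the graph problems to $11/7+\epsilon$, and $\omega=2$ would lower it to $3/2+\epsilon$.
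\end{abstract}

\section{Introduction}\label{s1}

\begin{table}[ht]
\caption{Cost per operation, up to arbitrarily small increases of the exponents. Here $\kappa<0.58$, $\iota$ is the number of nontrivial invariant factors, and weights are integers in $[-W,W]$.}
\label{t1}
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|c|c}
Dynamic problem & Earlier bound & New bound\\ \hline
Characteristic polynomial, entry updates & $\iota n^2$ \cite{FS11} & $n^{1+\kappa}$\\
Characteristic polynomial, rank-one updates & $\iota n^2$ \cite{FS11} & $n^2$\\
Determinant, entries of degree $d$ & $dn^{\omega}$ \cite{St03} & $dn^{1+\kappa}$\\
Distances in an unweighted digraph & $n^{1.673}$ \cite{KS23} & $n^{1+\kappa}$\\
Negative cycles, lightest perfect matching & $n^2$ (graph search) & $Wn^{1+\kappa}$
\end{tabular}
\end{center}
\end{table}

Table \ref{t1} lists five problems in which an $n\times n$ matrix or a graph with $n$ vertices is modified on-line, together with the best earlier bounds known to us and the bounds proved in this paper. Our algorithms are randomized, err with polynomially small probability, and have the following features:
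\begin{itemize}\itemsep=-0.6mm
\item The matrices need not be generic, diagonalizable or symmetric
\item The answers are exact, and the cost bounds hold for every single operation
\item The updates may depend on the earlier answers
\end{itemize}

Sankowski \cite{S04} showed how to maintain the determinant and the inverse in subquadratic time per entry update, and the paper \cite{BNS19} reached $O(n^{1.407})$. The characteristic polynomial has resisted these techniques, since maintaining its values at $n$ points separately takes more than quadratic time. Frandsen and Sankowski \cite{FS11} maintained the Frobenius normal form instead. They obtained nearly quadratic time for generic matrices, a quadratic lower bound for rank-one updates, and a linear lower bound for entry updates. This left open {\em whether the characteristic polynomial can be maintained in subquadratic time per entry update}. We prove that it can (see Corollary \ref{cochar}).

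The same obstacle appears in graph algorithms. A distance is the lowest power of $z$ in an entry of $(I-zA)^{-1}$, for a randomly weighted adjacency matrix $A$. The dynamic algorithms of \cite{S05a}, \cite{BNS19}, \cite{BFN22}, and \cite{KS23} truncate this power series and assemble long paths from short ones through a sample of vertices. The fastest of them, due to Karczmarz and Sankowski \cite{KS23}, also uses the Frobenius form and supports updates and queries in time $O(n^{1.673})$. Its exponent would still be $13/8$ if $\omega$ were 2. We maintain the rational functions without truncation and pass below $13/8$ with the existing algorithms for matrix multiplication.

Our starting point is the method of Pan \cite{P90}, \cite{P13}. He multiplies a structured matrix by Vandermonde matrices in order to move it into a class where the given task is easier, and in \cite{P13} he then approximates the resulting Cauchy matrix by a hierarchy of blocks of low rank. Our input matrix has no structure, but its {\em changes} do. Indeed let $A=Q\Lambda Q^{-1}$ and $A+UV^T=Q'\Lambda'Q'^{-1}$, where $\Lambda$ and $\Lambda'$ are diagonal and $U$ and $V$ have $k$ columns. Then $C=Q^{-1}Q'$ satisfies
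$$\Lambda C-C\Lambda'=-(Q^{-1}U)(V^TQ'),$$
and so it is a Cauchy-like matrix of displacement rank at most $k$ (for $k=1$ this underlies the eigensolver of \cite{GE95}). This suggests recording $k$ updates with $O(kn)$ parameters and applying them to the $n^2$ stored entries all at once.

Eigenvectors may not exist over the given field, and so we use block Krylov multipliers, which have the structure of Vandermonde type and lead to the structure of Toeplitz type. They split the resolvent $(zI-A)^{-1}$, the matrix version of the Cauchy kernel, into a part of low degree and a part of low rank. Recursion yields a hierarchy of terms, in each of which the product of the rank and the degree is about $n$. A term of rank $\rho$ needs recomputing only about once in $\rho$ updates.

Several ingredients have known ancestors. Block Krylov projections and matrix fractions are used in the static algorithms of \cite{KV05} and \cite{PS07}. Storjohann \cite{St15} writes the inverse of a polynomial matrix as a sum of outer products graded by the invariant factors. Our schedule of recomputation is of the kind described in \cite{O83}. Our contribution is a graded representation that can be updated level by level, whatever the invariant factors are.

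The paper is arranged as follows. Section \ref{sdef} collects definitions and known results. In Sections \ref{ssing} and \ref{scomp} we apply transformations of matrix structures to compress an inverse. We update a compressed inverse in Section \ref{supd} and combine the two operations into a hierarchy in Section \ref{shier}. Section \ref{sdyn} contains the dynamic algorithms, including our main Theorem \ref{thmain}, and their applications to graphs. Section \ref{scnc} lists some remaining problems.

\section{Definitions and auxiliary facts}\label{sdef}

We work over a field $\F$. A ``flop'' is an arithmetic operation, a zero test or a random choice in $\F$. A cost $O^*(f)$ means that for every fixed $\epsilon>0$ there is an algorithm of cost $O(f^{1+\epsilon})$. The input matrices have order $n$ and degree at most $d\ge1$, and we write $N=nd$.

\subsection{Matrix products and random choices}\label{smm}

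{\bf Exponents.} Let $\omega(a,b,c)$ be the exponent of the multiplication of an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix, and let $\omega=\omega(1,1,1)<2.5$. This function is symmetric, homogeneous and convex \cite{LR83}. Define
$$\kappa=\min\{x\ge0:~\omega(1,x,x)\le 3x\}.$$
For $x\le1$ we have $1+x\le\omega(1,x,x)\le1-x+\omega x$, and hence
\begin{equation}\label{eqkappa}
1/2\le\kappa\le 1/(4-\omega).
\end{equation}
The bounds $\omega(1,1,1.5)<2.795$ and $\omega(1,1,2)<3.251$ of \cite{VXXZ24} and convexity give $\omega(1,1,1.7245)<3$. Therefore $\kappa\le1/1.7245<0.58$ over every field.

Let $\mu(n,k)\ge nk$ bound the cost of a matrix product whose three dimensions are $n$, $k$ and $k$, in any order. Partitioning into blocks shows that
\begin{equation}\label{eqtile}
\text{a product with dimensions $n,a,b$ costs }O(ab\,\mu(n,k)/k^2)\text{ if }a,b\ge k.
\end{equation}

{\bf Randomization.} We consider sequences of $N^{O(1)}$ operations. An event holds {\em with high probability (whp)} if its failure probability can be made less than $N^{-c}$ for any prescribed constant $c$. We draw random scalars independently and uniformly from a subset of $\F$ whose cardinality is a sufficiently large power of $N$. If $\F$ is too small, we pass to an extension of degree $O(\log N)$. By the Schwartz--Zippel lemma, a nonzero polynomial of degree $N^{O(1)}$ does not vanish at a random point whp. We interrupt a Las Vegas subroutine at twice its expected cost and repeat it up to $O(\log N)$ times. All our auxiliary problems have sizes polynomially related to $N$, and so the notation $O^*$ absorbs these logarithmic factors.

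In each of our dynamic problems the correct answers are unique. Fix the random choices of an adversary who sees only the answers. Up to the first error this adversary produces one fixed sequence of operations, namely its response to the correct answers. Thus it suffices to bound the error probability for fixed sequences.

\subsection{Polynomial matrices}

The degree of a rational function in $z$ is the degree of its numerator minus that of its denominator. The degree of a matrix is the largest degree of its entries, so that $\deg(XY)\le\deg X+\deg Y$.

\begin{definition}
A square matrix $M$ over $\F[z]$ has {\em height at most} $\delta$ if it is nonsingular, $\deg M\le\delta$, and $\deg M^{-1}\le\delta$.
\end{definition}

In particular this holds if $\deg M=\delta$ and the coefficient of $z^\delta$ is nonsingular. Products, quotients, greatest common divisors, shifts of the variable, multipoint evaluation and interpolation for polynomials of degree $\delta$ cost $O^*(\delta)$ flops \cite{GG13}. Hence a product of matrices of degree $\delta$ costs essentially $\delta$ times as much as a product of constant matrices of the same sizes.

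\begin{theorem}\label{thsmith} (See \cite{St03}.)
The determinant and the Smith normal form of a nonsingular $r\times r$ polynomial matrix of degree at most $\delta$ can be computed by a Las Vegas algorithm in $O^*(r^\omega\delta)$ flops.
\end{theorem}

\subsection{Toeplitz-like matrices}

Let $Z_f$ be the square matrix with ones on the first subdiagonal, $f$ in the upper right corner, and zeros elsewhere, and let $J$ be the reversal matrix. Their orders are determined by the context. A {\em displacement generator of length} $\alpha$ for a matrix $T$ is a pair $(F,G)$ of matrices with $\alpha$ columns such that $Z_1T-TZ_0=FG^T$. It determines $T$. For a rectangular Toeplitz matrix $S$, the matrix $Z_eS-SZ_f$ vanishes outside its first row and last column.

\begin{theorem}\label{thbjs} (See \cite{BJS08}, \cite{BJMS17}.)
Let an $a\times b$ matrix $T$ be given by a displacement generator of length $\alpha\le\min\{a,b\}$, and let $s=\max\{a,b\}$. Then $O^*(\alpha^{\omega-1}s)$ flops suffice to multiply $T$ or $T^T$ by $\alpha$ vectors. If $T$ is square and nonsingular, then a Las Vegas algorithm multiplies $T^{-1}$ by $\alpha$ vectors within the same bound.
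\end{theorem}

\section{Transformation of singular Toeplitz-like systems into nonsingular ones}\label{ssing}

We will need to solve singular systems with many right-hand sides. Random diagonal scaling would destroy the Toeplitz structure. So we pass to the Cauchy structure by means of Vandermonde multipliers, scale there, and return, as in \cite[Section 5]{P13}. The outcome is a variant of the preconditioner of \cite{KS91}.

\begin{theorem}\label{thsing}
Let an $a\times b$ matrix $T$ of a known rank $\nu$ be given by a displacement generator of length $\alpha\le\nu-4$, and let $s=\max\{a,b\}$. Let $C$ have at most $\alpha$ columns, all in the range of $T$. Then whp $O^*(\alpha^{\omega-1}s)$ flops yield a solution $Y$ of the equation $TY=C$.
\end{theorem}
\begin{proof}
Fix distinct nonzero knots $x_1,\dots,x_s$. Let $\mathsf V_{p,p'}$ be the Vandermonde matrix with the entries $x_i^j$, $1\le i\le p$, $0\le j<p'$. For random vectors ${\bf g}$ and ${\bf h}$ define
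$$H_1=\mathsf V_{a,\nu}^T\diag({\bf g})\mathsf V_{a,a},\qquad H_2=\mathsf V_{b,b}^T\diag({\bf h})\mathsf V_{b,\nu}.$$
These are Hankel matrices, whose entries are weighted power sums computable in $O^*(s)$ flops. The matrix $\Gamma=\mathsf V_{a,a}T\mathsf V_{b,b}^T$ has rank $\nu$. Expand $\det(H_1TH_2)$ by the Cauchy--Binet formula. For two sets $\mathcal I$ and $\mathcal J$ of $\nu$ indices, the coefficient of $\prod_{i\in\mathcal I}g_i\prod_{j\in\mathcal J}h_j$ is the minor $\det\Gamma_{\mathcal I,\mathcal J}$ times two nonzero Vandermonde determinants. One of these coefficients is nonzero, and so $H_1TH_2$ is nonsingular whp.

Now $S_1=JH_1$ and $S_2=H_2J$ are Toeplitz matrices, and the nonsingular matrix $T'=S_1TS_2$ satisfies
\begin{align*}
Z_1T'-T'Z_0={}&(Z_1S_1-S_1Z_1)TS_2+S_1(Z_1T-TZ_0)S_2\\
&+S_1T(Z_0S_2-S_2Z_0).
\end{align*}
This gives a generator of length $\alpha+4$ at the price of $O(\alpha)$ Toeplitz-by-vector products and $O(1)$ products of $T$ and $T^T$ by vectors. Compute $Y=S_2T'^{-1}S_1C$ by Theorem \ref{thbjs}. Since $\rank(TS_2)=\nu=\rank T$, we have $C=TS_2Y_0$ for some $Y_0$. Then $S_1C=T'Y_0$, whence $Y=S_2Y_0$ and $TY=C$.
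\end{proof}

\section{Compression of an inverse by means of Vandermonde-like multipliers}\label{scomp}

\begin{definition}\label{defsplit}
Let $P$ be a nonsingular polynomial matrix. A {\em splitting} of $P^{-1}$ is an identity
\begin{equation}\label{eqsplit}
\sigma P^{-1}=E+LM^{-1}R,
\end{equation}
where $\sigma\ne0$ is a scalar polynomial and $E$, $L$, $M$, and $R$ are polynomial matrices. We call $M$ its {\em core}. The splitting has {\em degree at most} $\delta$ if $\sigma$, $E$, $L$, and $R$ have degrees at most $\delta$ and $M$ has height at most $\delta$.
\end{definition}

The following theorem trades the order of a matrix for its degree. The factor $\tau$ in it is what frees us from genericity assumptions.

\begin{theorem}\label{thcomp}
Let $M$ be an $r\times r$ matrix of height at most $\delta\ge1$, let $1\le\rho<r$, and write $m=\lceil r\delta/\rho\rceil$. Then whp $O^*(r^\omega m)$ flops yield a splitting
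\begin{equation}\label{eqcomp}
\tau M^{-1}=X+L'M'^{-1}R'
\end{equation}
of degree at most $4m$ whose core $M'$ has order $2\rho$.
\end{theorem}
\begin{proof}
(a) {\em The factor $\tau$.} Compute the invariant factors $s_r\mid\dots\mid s_2\mid s_1$ of $M$ by Theorem \ref{thsmith}. The module
$$\mathcal M=\F[z]^r/M\F[z]^r\cong\bigoplus_{i=1}^r\F[z]/(s_i)$$
has dimension $\deg\det M\le r\delta$ over $\F$. Put $\tau=s_{\rho+1}$. Then $\deg\tau\le r\delta/(\rho+1)\le m$. Multiplication by $\tau$ annihilates the summands with $i>\rho$. Hence $\tau\mathcal M$ is the direct sum of $\rho$ cyclic modules of dimensions $D_i=\deg s_i-\deg\tau$, $i\le\rho$. Its dimension $D=\sum_{i\le\rho}D_i\le r\delta$ is known to us.

(b) {\em The multiplier.} Every class of $\mathcal M$ contains a vector of degree less than $\delta$. Indeed, if ${\bf w}$ is the polynomial part of $M^{-1}{\bf v}$, then ${\bf v}-M{\bf w}=M(M^{-1}{\bf v}-{\bf w})$ is such a vector. For an $r\times2\rho$ matrix $B$ of degree less than $\delta$, consider the $\F$-linear map
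$$K_B:~\{{\bf y}\in\F[z]^{2\rho}:~\deg{\bf y}<m\}\to\tau\mathcal M,\qquad {\bf y}\mapsto\text{the class of }\tau B{\bf y}.$$
It is surjective for some $B$. To see this, take a generator $\gamma_i$ of the $i$th summand of $\tau\mathcal M$ and list the elements $z^{jm}\gamma_i$ for $0\le j<\lceil D_i/m\rceil$ and $i\le\rho$. There are at most $D/m+\rho\le2\rho$ of them, and their multiples by $1,z,\dots,z^{m-1}$ span $\tau\mathcal M$. It remains to let the columns of $\tau B$ represent them.

The matrix of $K_B$ depends linearly on the coefficients of $B$. So one of its $D\times D$ minors is a nonzero polynomial of degree $D$ in these coefficients. Choose them at random. Then $K_B$ is surjective whp.

(c) {\em The splitting.} By surjectivity there exist polynomial matrices $X$, $R'$, $L'$, and $Y$ such that $\deg R'<m$, $\deg Y<m$, and
\begin{equation}\label{eqsyst}
MX+\tau BR'=\tau I_r,\qquad ML'+\tau BY=z^m\tau B.
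\end{equation}
Put $M'=z^mI_{2\rho}-Y$, a matrix of height at most $m$. The second equation says that $\tau M^{-1}B=L'M'^{-1}$. Pre-multiply the first equation by $M^{-1}$, substitute this expression, and obtain (\ref{eqcomp}). Since $\delta\le m$, the matrices $MX$ and $ML'$ have degrees less than $3m$. Since $\deg M^{-1}\le\delta$, the matrices $X$ and $L'$ have degrees less than $4m$.

(d) {\em The computation.} Let $T$ be the matrix of the map
$$({\bf x},{\bf y})\mapsto M{\bf x}+\tau B{\bf y},\qquad\deg{\bf x}<4m,\quad\deg{\bf y}<m,$$
acting on coefficient vectors. It has size $5rm\times(4rm+2\rho m)$ and is an $r\times(r+2\rho)$ array of Toeplitz blocks. The matrix $Z_1T-TZ_0$ vanishes outside the first rows of the block rows and the last columns of the block columns. So we can read off a generator of length $\alpha=4r$.

The kernel of $T$ projects bijectively onto the kernel of $K_B$. Indeed, for ${\bf y}$ in the latter kernel the vector ${\bf x}=-M^{-1}\tau B{\bf y}$ is polynomial and has degree less than $4m$. Therefore $\rank T=4rm+D$. This number is known, and it is at least $\alpha+4$ because $m\ge2$. Equations (\ref{eqsyst}) form a consistent system with the matrix $T$ and $r+2\rho\le\alpha$ right-hand sides. Theorem \ref{thsing} solves it in $O^*(r^{\omega-1}\cdot rm)$ flops, and part (c) applies to any solution.
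\end{proof}

\begin{remark} {\bf (The structure of the multiplier.)}
Let $\mathcal A$ be the matrix of multiplication by $z$ in $\tau\mathcal M$. Then $K_B$ is a block Krylov matrix, and $\mathcal AK_B-K_BZ_0^{2\rho}$ vanishes outside its last $2\rho$ columns. This is a block form of the displacement equation of a Vandermonde matrix. The multiplier $K_B$ intertwines $\mathcal A$ with the block companion matrix of $M'$, which is Toeplitz-like with displacement rank $O(\rho)$.
\end{remark}

\section{Low-rank updates in terms of splittings}\label{supd}

An update of rank $b$ borders the core by $b$ rows and columns and leaves $\sigma$ and $E$ intact. This is a version of the Sherman--Morrison--Woodbury formula in which nothing has to be inverted.

\begin{theorem}\label{thupd}
Assume a splitting (\ref{eqsplit}) of degree at most $\delta$ and two $n\times b$ polynomial matrices $U$ and $V$ of degrees at most $\delta$. Suppose that $\widehat P=P+UV^T$ is nonsingular and $\deg\widehat P^{-1}\le\delta$. Write
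\begin{equation}\label{eqhat}
\widehat M=\begin{pmatrix}M&RU\\-V^TL&\sigma I_b+V^TEU\end{pmatrix},\quad
\widehat L=(L~|~-EU),\quad\widehat R=\begin{pmatrix}R\\V^TE\end{pmatrix}.
\end{equation}
Then $\sigma\widehat P^{-1}=E+\widehat L\widehat M^{-1}\widehat R$ is a splitting of degree at most $9\delta$.
\end{theorem}
\begin{proof}
The matrices in (\ref{eqhat}) have degrees at most $3\delta$. The Schur complement of $M$ in $\widehat M$ is $S=\sigma(I_b+V^TP^{-1}U)$, and it has the inverse $S^{-1}=\sigma^{-1}(I_b-V^T\widehat P^{-1}U)$. Hence $\widehat M$ is nonsingular. Each of the matrices $S^{-1}$, $M^{-1}RU$, and $V^TLM^{-1}$ has degree at most $3\delta$, and so block inversion gives $\deg\widehat M^{-1}\le9\delta$.

For a vector ${\bf c}$ put ${\bf x}=\widehat P^{-1}{\bf c}$, ${\bf y}=V^T{\bf x}$, and ${\bf w}=M^{-1}R({\bf c}-U{\bf y})$. Since $P{\bf x}={\bf c}-U{\bf y}$, equation (\ref{eqsplit}) gives
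\begin{equation}\label{eqx}
\sigma{\bf x}=E{\bf c}+L{\bf w}-EU{\bf y}.
\end{equation}
The definition of ${\bf w}$ and equation (\ref{eqx}) pre-multiplied by $V^T$ together say that $\widehat M\binom{\bf w}{\bf y}=\widehat R{\bf c}$. Thus (\ref{eqx}) turns into $\sigma{\bf x}=(E+\widehat L\widehat M^{-1}\widehat R){\bf c}$.
\end{proof}

\section{Hierarchical representation of an inverse}\label{shier}

Updates enlarge the core, and compression shrinks it. We alternate the two operations on a bounded number of scales and never form the matrix $E$ explicitly.

Fix a constant $\eta>0$, an integer $k$ with $1\le k<n$, and a number $\lambda$ such that
\begin{equation}\label{eqlam}
\lambda\ge\sqrt n,\qquad\lambda\ge\mu(n,k)/k^2.
\end{equation}
Note that $\lambda k\ge n$. Put $q=\lceil n^\eta\rceil\ge2$, and let $\ell$ be the least integer such that $kq^\ell\ge n$. Then $1\le\ell\le\lceil1/\eta\rceil$. For $g=0,\dots,\ell$ write
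$$\rho_g=kq^{\ell-g},\qquad\delta_g=(160q)^gd.$$
We have $\rho_1<n\le\rho_0<qn$. With constants depending on $\eta$, it follows that
\begin{equation}\label{eqprod}
\rho_g\delta_g=O(qN),\qquad\rho_{g-1}\delta_g=O(q^2N).
\end{equation}

\begin{definition}\label{deflevel}
A splitting (\ref{eqsplit}) for an $n\times n$ matrix $P$ has {\em level} $g$ if its degree is at most $\delta_g$, its core has order at most $2\rho_g$, and it is stored as follows. The items $\sigma$, $L$, $M$, and $R$ are explicit, whereas $E$ is given by the factors of a sum
\begin{equation}\label{eqE}
E=\sum_{h=1}^g\theta_hF_hG_h.
\end{equation}
Here $\theta_h$ is a scalar polynomial of degree at most $\delta_g$, and $F_h$ and $G_h^T$ are polynomial matrices of degrees at most $\delta_h$ with $n$ rows and at most $4\rho_{h-1}$ columns.
\end{definition}

A matrix $P$ of height at most $d$ has the splitting of level 0 given by $\sigma=1$, $E=0$, $L=R=I_n$, and $M=P$. Equations (\ref{eqprod}) and (\ref{eqE}) imply that at every level
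\begin{equation}\label{eqentry}
\text{an entry of $E$ can be computed in }O^*(q^2N)\text{ flops.}
\end{equation}

\begin{lemma}\label{lestep}
Let $1\le g\le\ell$. Assume a splitting of $P^{-1}$ of level $g-1$ and matrices $U$ and $V$ of degrees at most $d$ with at most $2\rho_{g-1}$ columns, such that $\widehat P=P+UV^T$ has height at most $d$. Then whp $O^*(q^4\lambda\rho_gN)$ flops yield a splitting of $\widehat P^{-1}$ of level $g$. If $U=V=0$, then $O^*(q^4dn^\omega)$ flops also suffice.
\end{lemma}
\begin{proof}
Append zero columns so that $U$ and $V$ have exactly $2\rho_{g-1}$ columns. Apply Theorem \ref{thupd}. The core $\widehat M$ has height at most $9\delta_{g-1}$ and has an order $r$ such that $\rho_g<r\le4\rho_{g-1}=4q\rho_g$. Apply Theorem \ref{thcomp} to it with $\rho=\rho_g$, so that $m\le36q\delta_{g-1}$. Substitute the resulting expression for $\tau\widehat M^{-1}$ and obtain
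$$\tau\sigma\widehat P^{-1}=\big(\tau E+(\widehat LX)\widehat R\big)+(\widehat LL')M'^{-1}(R'\widehat R).$$
This splitting has a core of order $2\rho_g$ and has degree at most $(144q+18)\delta_{g-1}\le\delta_g$. To put it into the form (\ref{eqE}), multiply the old scalars $\theta_h$ by $\tau$ and add the term with $\theta_g=1$, $F_g=\widehat LX$, and $G_g=\widehat R$.

Next we estimate the cost by using (\ref{eqtile}), (\ref{eqlam}), and (\ref{eqprod}).

(i) We compute $EU$ as $\sum_h\theta_hF_h(G_hU)$. The two matrix products in the $h$th term have dimensions $n$, $O(\rho_{h-1})$, and $O(\rho_{g-1})$ and have degree $O(\delta_h)$. They cost $O^*(\lambda\rho_{g-1}\rho_{h-1}\delta_h)=O^*(q^3\lambda\rho_gN)$. Multiplication by $\theta_h$ costs $O^*(n\rho_{g-1}\delta_{g-1})=O^*(qnN)$, and $n\le\lambda\rho_g$. We compute $V^TE$ in the same way.

(ii) The products $RU$, $V^TL$, $V^T(EU)$, $\widehat LX$, $\widehat LL'$, and $R'\widehat R$ have dimensions $n$, $O(\rho_{g-1})$, and $O(\rho_{g-1})$ and have degree $O(\delta_g)$. They cost $O^*(\lambda\rho_{g-1}^2\delta_g)=O^*(q^3\lambda\rho_gN)$.

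(iii) Compression costs $O^*(r^\omega\delta_g)=O^*(q^4\rho_g^{\omega-2}\rho_gN)$, and $\rho_g^{\omega-2}\le\sqrt n\le\lambda$.

If $U=V=0$, then step (i) disappears. Performing step (ii) by square blocks of order $r$, we bound the total cost by $O^*((1+n/r)r^\omega\delta_g)$. This is $O^*(q^4dn^\omega)$ because $r\delta_g=O(q^2N)$ and $r\le4qn$.
\end{proof}

\begin{theorem}\label{thhier}
Let $P_0,P_1,\dots$ be $n\times n$ matrices of height at most $d$. Suppose that the $t$th update supplies polynomial vectors ${\bf u}_t$ and ${\bf v}_t$ of degrees at most $d$ such that $P_t=P_{t-1}+{\bf u}_t{\bf v}_t^T$. Then there is an algorithm that uses $O^*(q^4dn^\omega)$ flops for preprocessing and $O^*(q^4\lambda N)$ flops for each update and whp provides the following splittings of level $\ell$: one of $P_0^{-1}$ after preprocessing, and one of $P_t^{-1}$ by the end of update $t+k-1$, for every positive multiple $t$ of $k$.
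\end{theorem}
\begin{proof}
At preprocessing compute splittings of $P_0^{-1}$ of all levels by applying Lemma \ref{lestep} with $U=V=0$. For every level $g$ and every positive multiple $t$ of $\rho_g$ we run a job $(g,t)$, which computes a splitting of $P_t^{-1}$ of level $g$. We spread its work evenly over the updates $t,\dots,t+\rho_g-1$.

The job $(0,t)$ adds the last $\rho_0$ updates to the matrix $P_{t-\rho_0}$ left by its predecessor. This is a product with dimensions $n$, $\rho_0$, and $n$, and by (\ref{eqtile}) it costs $O^*(\lambda\rho_0N)$.

For $g\ge1$ put
$$t'=\max\{0,(\lfloor t/\rho_{g-1}\rfloor-1)\rho_{g-1}\}.$$
Either $t'=0$ or $t'+\rho_{g-1}\le t$. In both cases a splitting of $P_{t'}^{-1}$ of level $g-1$ is ready before update $t$. Moreover $t-t'<2\rho_{g-1}$. The job $(g,t)$ applies Lemma \ref{lestep} to that splitting and to the updates $t'+1,\dots,t$.

At any time at most one job is running at each of the $\ell+1$ levels, and it spends $O^*(q^4\lambda N)$ flops per update. Finally recall that $\rho_\ell=k$.
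\end{proof}

\section{Fast dynamic computations with polynomial matrices and extensions}\label{sdyn}

\subsection{Rank-one updates}

\begin{theorem}\label{thrank1}
Assume matrices $P_t$ and updates as in Theorem \ref{thhier}. After preprocessing in $O^*(dn^\omega)$ flops one can perform each of the following operations in $O^*(dn^2)$ flops, and whp all results are correct:

(i) process an update and output $\det P_t$;

(ii) output ${\bf x}^TP_t^{-1}{\bf y}$ for given polynomial vectors ${\bf x}$ and ${\bf y}$ of degrees at most $d$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{thhier} with $k=1$ and $\lambda=2n$. After each update we have a splitting of the current inverse with a core of order at most 2. By (\ref{eqprod}) the vectors ${\bf x}^TF_h$, $G_h{\bf y}$, ${\bf x}^TL$, and $R{\bf y}$ cost $O^*(q^2nN)$ flops. They give us ${\bf x}^TP_t^{-1}{\bf y}$, as a reduced fraction, within the same bound. Compute $\det P_0$ by Theorem \ref{thsmith} and then use the identity
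\begin{equation}\label{eqdet}
\det P_t=(1+{\bf v}_t^TP_{t-1}^{-1}{\bf u}_t)\det P_{t-1}.
\end{equation}
Since $\eta$ is arbitrarily small, the notation $O^*$ absorbs the powers of $q$.
\end{proof}

\subsection{Entry updates}

For entry updates we stop the hierarchy at $k\approx n^\kappa$. We treat the most recent updates by applying Theorem \ref{thrank1} to the bordered core, whose order is only $O(k)$.

\begin{theorem}\label{thentry}
Let $P_0,P_1,\dots$ be $n\times n$ matrices of height at most $d$, each differing from its predecessor in one entry. After preprocessing in $O^*(dn^\omega)$ flops, one can process an update and output $\det P_t$, or output a requested entry of $P_t^{-1}$, in $O^*(dn^{1+\kappa})$ flops. Whp all results are correct.
\end{theorem}
\begin{proof}
Write the $t$th update as ${\bf u}_t{\bf v}_t^T$, where ${\bf v}_t$ is a coordinate vector and ${\bf u}_t$ is a coordinate vector times a polynomial of degree at most $d$. We may assume that $n$ is large. Apply Theorem \ref{thhier} with $k=\lceil n^\kappa\rceil$. By the definition of $\kappa$ and by (\ref{eqkappa}), we can satisfy (\ref{eqlam}) with $\lambda=O^*(n^\kappa)$.

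(a) {\em The small matrix.} Fix $j\ge0$ and the splitting (\ref{eqsplit}) of $P_{jk}^{-1}$ of level $\ell$. Let $U$ and $V$ be $n\times4k$ matrices, initially zero, and define $\widehat M$ by (\ref{eqhat}). To {\em insert} update $jk+i$, for $i=1,\dots,4k$ in this order, first set the $i$th column of $U$ to ${\bf u}_{jk+i}$ and then set the $i$th column of $V$ to ${\bf v}_{jk+i}$. The first step changes one column of $\widehat M$, and the second step changes one row.

After either step $P_{jk}+UV^T$ is one of the matrices $P_t$. By Theorem \ref{thupd}, therefore, $\widehat M$ always has height at most $9\delta_\ell$. Its order is at most $6k$. We maintain it by Theorem \ref{thrank1}. By (\ref{eqprod}), the initialization costs $O^*(k^\omega\delta_\ell)=O^*(qk^2N)$ flops and every operation costs $O^*(k^2\delta_\ell)=O^*(qkN)$ flops.

The new column and row of $\widehat M$ are determined by one column of $R$, one row of $L$, and $O(k)$ entries of $E$, because the columns of $U$ and $V$ have at most one nonzero entry each. By (\ref{eqentry}) an insertion thus costs $O^*(q^2kN)$ flops.

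(b) {\em Queries.} Suppose that all updates up to the current time $t\le(j+4)k$ have been inserted. By Theorem \ref{thupd},
$$\sigma\,(P_t^{-1})_{a,b}=E_{a,b}+({\bf e}_a^T\widehat L)\,\widehat M^{-1}(\widehat R{\bf e}_b),$$
where ${\bf e}_a$ and ${\bf e}_b$ are coordinate vectors. The right-hand side requires $O(k)$ entries of $E$ and one query of type (ii) in Theorem \ref{thrank1}. So it costs $O^*(q^2kN)$ flops. One such query per update maintains the determinant by (\ref{eqdet}).

(c) {\em The schedule.} For $j=0$ we initialize the small matrix at preprocessing, insert the updates as they arrive, and use it up to time $4k$. For $j\ge1$ the splitting of $P_{jk}^{-1}$ is ready by time $(j+1)k$. During the next $k$ updates we initialize the small matrix. During the following $k$ updates we make three insertions per update, and so we catch up at time $(j+3)k$. From then until time $(j+4)k$ we insert the updates as they arrive and let this copy answer the queries.

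A bounded number of copies are in progress at any time. Hence each operation costs $O^*(q^4n^\kappa N)$ flops, and it remains to choose $\eta$ small.
\end{proof}

The matrix $zI-A$ has height at most 1 for every constant matrix $A$. Thus Theorems \ref{thrank1} and \ref{thentry} answer the question of Section \ref{s1}.

\begin{corollary}\label{cochar}
After preprocessing in $O^*(n^\omega)$ flops, the characteristic polynomial of an arbitrary $n\times n$ matrix over an arbitrary field can be maintained whp by using $O^*(n^{1+\kappa})$, and hence $O(n^{1.58})$, flops per entry update in the worst case. Under rank-one updates it can be maintained by using $O^*(n^2)$ flops per update.
\end{corollary}

\subsection{Extension to arbitrary polynomial matrices}

We remove the assumption on the height by a change of the variable. We treat singular matrices by random bordering, following the dynamic rank algorithm of \cite{S07}.

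\begin{theorem}\label{thmain}
Let $P$ be any $n\times n$ matrix over $\F[z]$ of degree at most $d$, and let an update replace one of its entries by any polynomial of degree at most $d$. After preprocessing in $O^*(dn^\omega)$ flops, each of the following operations takes $O^*(dn^{1+\kappa})$ flops in the worst case:

(i) process an update and output the polynomial $\det P$;

(ii) output a requested entry of $P^{-1}$, provided that $\det P\ne0$.

\noindent Whp all results in a sequence of $N^{O(1)}$ operations are correct.
\end{theorem}
\begin{proof}
Choose a random scalar $a$ and random constant $n\times n$ matrices $X$ and $Y$. For $0\le c\le n$ let $D_c$ be the diagonal matrix with $c$ ones followed by $n-c$ zeros. Write
$$\Pi_{t,c}=\begin{pmatrix}P_t&X&0\\0&I&D_c\\Y&0&I\end{pmatrix},\qquad Q_{t,c}(z)=z^d\,\Pi_{t,c}(a+1/z),$$
where $P_t$ is the matrix after $t$ updates. The Schur complement of the trailing $2n\times2n$ block of $\Pi_{t,c}$ is $P_t+XD_cY$, and $\det\Pi_{t,c}=\det(P_t+XD_cY)$. This determinant vanishes for $c<\corank P_t$, the corank being taken over $\F(z)$.

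For $c\ge\corank P_t$ it is a nonzero polynomial in $z$ and in the entries of $X$ and $Y$. Indeed, fix a maximal nonsingular submatrix of $P_t$. We can make $XD_cY$ equal to an indeterminate $\xi$ times a zero-one matrix matching the remaining rows with the remaining columns. Then the leading coefficient in $\xi$ is, up to sign, the determinant of that submatrix. Consequently whp $\Pi_{t,c}(a)$ is nonsingular for all $t$ and all $c\ge\corank P_t$. This matrix is the coefficient of $z^d$ in $Q_{t,c}$. Thus {\em the matrix $Q_{t,c}$ has height at most $d$ if $c\ge\corank P_t$ and is singular otherwise}.

We maintain $Q_{t,c}$ by Theorem \ref{thentry}, keeping $c=\corank P_t$ between the updates. Whp the initial value is the corank of $P_0(a)$. An update changes the corank by at most 1. To process it, first replace $c$ by $\min\{c+1,n\}$, then change the entry of $P$, and then decrease $c$ as long as $c>0$ and the determinant would stay nonzero. By (\ref{eqdet}), one query tests the latter condition before the decrease is made. Altogether we make at most four entry updates and three tests, and we visit only matrices of height at most $d$.

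If $c>0$, then $\det P_t=0$. If $c=0$, then $\det P_t=\det\Pi_{t,0}$, and $P_t^{-1}$ is the leading block of $\Pi_{t,0}^{-1}$. Undoing the change of the variable takes $O^*(N)$ flops per result.
\end{proof}

\begin{remark}\label{reopt} {\bf (Comparison with constant matrices.)}
For a constant nonsingular matrix $A$, the entry $(i,n+1)$ of the inverse of
$\left(\begin{smallmatrix}A&-I\\0&I-zZ_0\end{smallmatrix}\right)$
equals $\sum_j(A^{-1})_{i,j}z^{j-1}$. So already for $d=1$ the problem of Theorem \ref{thmain} includes maintaining $A^{-1}$ under entry updates with queries for whole rows. For that special case the exponent in \cite{S04} and \cite{BNS19} is about $1.53$, and it becomes $3/2$ if $\omega=2$. By (\ref{eqkappa}) our exponent also becomes $3/2$ if $\omega=2$.
\end{remark}

\subsection{Extension to distances, cycles and matchings}\label{sgraph}

Consider a graph with $n$ vertices, without loops or parallel edges, and with integer weights in $[-W,W]$ for $W\ge1$. An update inserts an edge, deletes it, or changes its weight. We use the algebraic encodings of \cite{S05b} and \cite{MVV87} over the field $\F_p$, where $p$ is an odd prime of the order of a sufficiently large power of $nW$. A flop then costs a polylogarithmic number of bit operations, and so the following bounds are bounds on the Boolean time.

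\begin{corollary}\label{cograph}
With preprocessing time $O^*(Wn^\omega)$ and worst case time $O^*(Wn^{1+\kappa})$ per update or query, one can do the following whp.

(i) In a digraph, report whether there is a cycle of negative weight and, if there is none, report the distance between any two requested vertices.

(ii) In a digraph with positive weights, report the minimum weight of a cycle.

(iii) In an undirected graph, report the set of the weights of all perfect matchings, and in particular the minimum weight.
\end{corollary}
\begin{proof}
Assign a variable $x_{u,v}$ to every ordered pair of vertices. Let $A$ have the entry $x_{u,v}z^{w(u,v)}$ for every arc $(u,v)$ of weight $w(u,v)$ and zeros elsewhere. The determinant of $I-A$ is a signed sum over all collections of vertex-disjoint cycles, including the empty one. For $s\ne t$ the entry $(s,t)$ of the adjugate of $I-A$ is a signed sum over all configurations made up of a simple path from $s$ to $t$ and such a collection disjoint from the path.

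In both sums distinct configurations give distinct monomials in the variables $x_{u,v}$, and the exponent of $z$ is the total weight. Hence the coefficient of $z^j$ is a nonzero polynomial, of degree at most $n$, if and only if there is a configuration of weight $j$. Substitute random values for the variables once and for all. Whp no nonzero coefficient vanishes at any time.

Apply Theorem \ref{thmain} to the matrix $z^W(I-A)$, of degree at most $2W$. There is a negative cycle if and only if $\det(I-A)$ contains a negative power of $z$. If there is none, then this determinant is nonzero because of the empty collection, and the distance from $s$ to $t$ is the lowest power of $z$ in $\det(I-A)\,((I-A)^{-1})_{s,t}$. The distance is infinite if this product vanishes. For positive weights the minimum weight of a cycle is the lowest power in $\det(I-A)-1$. This proves parts (i) and (ii).

For part (iii) apply Theorem \ref{thmain} to the skew-symmetric matrix whose entry $(u,v)$, for an edge with $u<v$, is $x_{u,v}z^{w(u,v)+W}$. An update of the graph changes two entries. The determinant is the square of the Pfaffian. By the same argument, whp the Pfaffian contains the power $z^{j+nW/2}$ if and only if some perfect matching has weight $j$. If the determinant is nonzero, write it as $cz^{2e}f(z)$ with $f(0)=1$. Newton's iteration computes $z^e\sqrt{f(z)}$ in $O^*(nW)$ flops, and this is the Pfaffian up to a nonzero constant factor.
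\end{proof}

\begin{remark} {\bf (The exponent $11/7$.)}
The preprint \cite{OAI26} states that $\omega\le9/4$ over the complex numbers. The exponent $\omega$ depends only on the characteristic of the field \cite[Chapter 15]{BCS97}, and a fixed bilinear algorithm over the rationals remains valid modulo all sufficiently large primes. Given that result, (\ref{eqkappa}) allows us to replace $1+\kappa$ by $11/7<1.572$ in Corollary \ref{cograph} and, in characteristic zero, in Corollary \ref{cochar} and Theorem \ref{thmain}. Our other bounds do not depend on \cite{OAI26}.
\end{remark}

\section{Conclusions}\label{scnc}

Transformations of matrix structures were devised in \cite{P90} and \cite{P13} for structured inputs. We applied them to unstructured matrices that change by terms of low rank. Multipliers of Vandermonde type gave us an exact hierarchical representation of the inverse of a polynomial matrix, whose levels can be refreshed at different rates. As a result we maintained the characteristic polynomial of any matrix in subquadratic time per entry update, removed the genericity assumption from the nearly quadratic bound for rank-one updates, and accelerated the dynamic computation of distances, negative cycles and the weights of perfect matchings.

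We do not claim that the exponent $1+\kappa$ is optimal, and several questions remain. (i) Can it be decreased to the exponent for row queries in Remark \ref{reopt} without assuming that $\omega=2$? A distance is a much shorter output than a polynomial, and so it may admit a still faster algorithm. (ii) Our algorithms are randomized and report weights rather than the paths and matchings themselves. Can these limitations be removed at the same cost? (iii) Over the rational and complex numbers we have counted only arithmetic operations and have proved nothing about precision. For Hermitian matrices the Cauchy-like factors of Section \ref{s1} are unitary, and the multipole approximations of \cite{P13} are a natural tool for seeking a numerically stable counterpart of Corollary \ref{cochar}.

\begin{thebibliography}{VXXZ24}
\bibitem[BCS97]{BCS97} P. B\"urgisser, M. Clausen, M. A. Shokrollahi, {\em Algebraic Complexity Theory}, Springer, 1997.
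\bibitem[BFN22]{BFN22} J. van den Brand, S. Forster, Y. Nazari, Fast deterministic fully dynamic distance approximation, {\em Proc. FOCS}, 2022.
\bibitem[BJMS17]{BJMS17} A. Bostan, C.-P. Jeannerod, C. Mouilleron, \'E. Schost, On matrices with displacement structure: generalized operators and faster algorithms, {\em SIAM J. Matrix Anal. Appl.} {\bf 38}, 2017.
\bibitem[BJS08]{BJS08} A. Bostan, C.-P. Jeannerod, \'E. Schost, Solving structured linear systems with large displacement rank, {\em Theoret. Comput. Sci.} {\bf 407}, 2008.
\bibitem[BNS19]{BNS19} J. van den Brand, D. Nanongkai, T. Saranurak, Dynamic matrix inverse: improved algorithms and matching conditional lower bounds, {\em Proc. FOCS}, 2019.
\bibitem[FS11]{FS11} G. S. Frandsen, P. Sankowski, Dynamic normal forms and dynamic characteristic polynomial, {\em Theoret. Comput. Sci.} {\bf 412}, 2011. Preliminary version in {\em Proc. ICALP}, 2008.
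\bibitem[GE95]{GE95} M. Gu, S. C. Eisenstat, A divide-and-conquer algorithm for the symmetric tridiagonal eigenproblem, {\em SIAM J. Matrix Anal. Appl.} {\bf 16}, 1995.
\bibitem[GG13]{GG13} J. von zur Gathen, J. Gerhard, {\em Modern Computer Algebra}, third edition, Cambridge University Press, 2013.
\bibitem[KS91]{KS91} E. Kaltofen, B. D. Saunders, On Wiedemann's method of solving sparse linear systems, {\em Proc. AAECC}, 1991.
\bibitem[KS23]{KS23} A. Karczmarz, P. Sankowski, Sensitivity and dynamic distance oracles via generic matrices and Frobenius form, {\em Proc. FOCS}, 2023.
\bibitem[KV05]{KV05} E. Kaltofen, G. Villard, On the complexity of computing determinants, {\em Comput. Complexity} {\bf 13}, 2005.
\bibitem[LR83]{LR83} G. Lotti, F. Romani, On the asymptotic complexity of rectangular matrix multiplication, {\em Theoret. Comput. Sci.} {\bf 23}, 1983.
\bibitem[MVV87]{MVV87} K. Mulmuley, U. V. Vazirani, V. V. Vazirani, Matching is as easy as matrix inversion, {\em Combinatorica} {\bf 7}, 1987.
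\bibitem[O83]{O83} M. H. Overmars, {\em The Design of Dynamic Data Structures}, Springer, 1983.
\bibitem[OAI26]{OAI26} OpenAI, An upper bound of 9/4 for the matrix multiplication exponent, preprint, github.com/openai/math, October 2026.
\bibitem[P90]{P90} V. Y. Pan, On computations with dense structured matrices, {\em Math. Comp.} {\bf 55}, 1990.
\bibitem[P13]{P13} V. Y. Pan, Transformations of matrix structures work again II, arXiv preprint, November 2013.
\bibitem[PS07]{PS07} C. Pernet, A. Storjohann, Faster algorithms for the characteristic polynomial, {\em Proc. ISSAC}, 2007.
\bibitem[S04]{S04} P. Sankowski, Dynamic transitive closure via dynamic matrix inverse, {\em Proc. FOCS}, 2004.
\bibitem[S05a]{S05a} P. Sankowski, Subquadratic algorithm for dynamic shortest distances, {\em Proc. COCOON}, 2005.
\bibitem[S05b]{S05b} P. Sankowski, Shortest paths in matrix multiplication time, {\em Proc. ESA}, 2005.
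\bibitem[S07]{S07} P. Sankowski, Faster dynamic matchings and vertex connectivity, {\em Proc. SODA}, 2007.
\bibitem[St03]{St03} A. Storjohann, High-order lifting and integrality certification, {\em J. Symbolic Comput.} {\bf 36}, 2003.
\bibitem[St15]{St15} A. Storjohann, On the complexity of inverting integer and polynomial matrices, {\em Comput. Complexity} {\bf 24}, 2015.
\bibitem[VXXZ24]{VXXZ24} V. Vassilevska Williams, Y. Xu, Z. Xu, R. Zhou, New bounds for matrix multiplication: from alpha to omega, {\em Proc. SODA}, 2024.
\end{thebibliography}
\end{document}
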